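\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\size}{size}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Characterisation of the Efficiently Computable\\ Free Energies of Finite-Range Lattice Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The free energy of a lattice model, as a function of the temperature and the external fields, contains all of its equilibrium thermodynamics. We determine which functions, among those computable in subexponential time, are free energies of models with a finite alphabet, shift-invariant finite-range interactions and no hard constraints.

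Namely, on a bounded range of parameters, minus the free energy of a non-degenerate model is Lipschitz, non-decreasing in the temperature $T$, and convex with curvature at least $e^{-C/T}$. Conversely, every efficiently computable function with these three properties is realised exactly by a nearest-neighbour model on $\Z^2$ with integer couplings. In particular, critical exponents can be prescribed or can fail to exist, the free energy can be smooth and nowhere analytic, and chaotic temperature dependence with a prescribed set of limit magnetisations occurs at positive temperature.

\medskip\noindent\textbf{Keywords:} Free Energy, Phase Transitions, Wang Tiles, Renormalisation, Computability.

\medskip\noindent\textbf{MSC2020 subject classifications:} Primary 82B20, 37D35; Secondary 82B26, 82B28, 37B51, 68Q17.
\end{abstract}

\section{Introduction}

\subsection{Background}

Which macroscopic laws can come out of a local microscopic interaction? For finite-range lattice models, the free energy is analytic in dimension one, and at high temperature in every dimension. Elsewhere, the usual picture is that of finitely many analytic pieces, which meet at first-order transitions or at critical points with universal exponents. This picture comes from particular models and from perturbative regimes. The general theory gives little more than strong convexity~\cite{GR,DN}.

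Without locality, there is no such picture. Kucherenko and Quas~\cite{KQ}, following their work with Wolf~\cite{KQW}, showed that on a half-line every function satisfying the obvious restrictions is the pressure of a \emph{continuous} potential. Hou, Lin and Tian~\cite{HLT} recently extended this to the whole parameter space. These potentials have infinite range, and they store the target function in infinitely many coupling constants.

With finitely many couplings, the target has to be computed by the model itself. This is known to be possible when thermal noise is absent or vanishing. Hochman and Meyerovitch~\cite{HM} characterised the entropies of multidimensional subshifts of finite type. Aharonov and Irani~\cite{AI} and Watson and Cubitt~\cite{WC} encoded computations in the ground state energy. Building on Chazottes and Hochman~\cite{CH}, Gayral, Sablik and Taati~\cite{GST} characterised the sets of zero-temperature accumulation points of uniformly chaotic finite-range models. They also proved that the pressure of a computable potential on a full shift is a computable function of the temperature. The present paper starts from the converse question.

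The obstacle is that, at a fixed positive temperature, tiling errors occur with positive density. In~\cite{GST}, each temperature is controlled through finitely many scales of a hierarchical tiling, so the description becomes exact only in the limit $T\to0$. Some structures are known to survive noise at all scales. Mi\k{e}kisz and Taati~\cite{MT} constructed a four-dimensional quasicrystal, and Balasubramanian, Davydova, Lin and Thorngren~\cite{BDLT} proved the stability of a planar memory whose interactions are not shift-invariant. We know of no earlier method to prescribe the free energy of a finite-range model on an interval of temperatures.

\subsection{Main Result}

A \emph{model} consists of a finite alphabet $\A$ and local functions $\varphi_0,\dots,\varphi_n$ on the full shift $\A^{\Z^d}$, with $n\ge0$. Here $\varphi_0$ is the energy per site, and $\varphi_i$ is the observable coupled to an external field $h_i$. For
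\[
\lambda=(T,h)\in D:=[0,1]\times[-1,1]^n ,
\]
minus the free energy per site is
\[
\psi(\lambda)=\sup_\mu\Big\{T s(\mu)-\mu(\varphi_0)+\sum_{i=1}^n h_i\,\mu(\varphi_i)\Big\},
\]
where $\mu$ ranges over the shift-invariant probability measures and $s(\mu)$ is the entropy per site. The maximisers are the \emph{equilibrium states}. The model is \emph{non-degenerate} if no non-trivial linear combination of the $\varphi_i$ has the same integral for all $\mu$.

\begin{definition}
A function $F:D\to\R$ is \emph{admissible} if it is Lipschitz, non-decreasing in $T$, and if there is a constant $C_F$ such that, for each $t\in(0,1)$,
\[
\lambda\mapsto F(\lambda)-e^{-C_F/t}|\lambda|^2\quad\text{is convex on }D\cap\{T\ge t\}.
\]
It is \emph{efficiently computable} if an algorithm, given $p$ and $\lambda\in D\cap2^{-p}\Z^{n+1}$, returns $F(\lambda)$ within $2^{-p}$ in time $2^{o(p)}$.
\end{definition}

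\begin{maintheorem}
In every non-degenerate model, in any dimension, $\psi$ is admissible.

Conversely, let $F$ be admissible and efficiently computable. Then there is a non-degenerate model on $\Z^2$, with an integer-valued nearest-neighbour energy and integer-valued single-site observables, such that $\psi=F$ on all of $D$.
\end{maintheorem}

The first part is Proposition~\ref{prop:necessary} and is essentially classical. The second part is Theorem~\ref{thm:realisation}. It extends to every $d\ge2$ by stacking independent planes, and to any bounded range of parameters by rescaling. By the analyticity results recalled above, it extends neither to $d=1$ nor to unbounded temperatures.

Efficient computability covers every function computable in polynomial time, in the usual sense of computable analysis. Some bound on the running time is unavoidable, since rational couplings give a function $\psi$ computable in doubly exponential time. We do not determine the exact threshold between the two bounds.

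The theorem shows that locality alone imposes no regularity on thermodynamics beyond convexity. Section~\ref{sec:applications} gives examples. The alphabets involved are enormous, and nothing here contradicts universality for the familiar models.

\subsection{Overview of the Paper}

\begin{itemize}
\item Section~\ref{sec:setting} fixes the terminology and states the result on cluster expansions that we use.
\item Section~\ref{sec:constraints} proves that admissibility is necessary.
\item Section~\ref{sec:tiles} builds a hierarchy of tilesets, using the fixed-point method of Durand, Romashchenko and Shen~\cite{DRS}, which goes back to G\'acs~\cite{Gacs}. The new feature is that the local statistics of a macro-tile do not depend on the computation it performs. The masking used for this is borrowed from zero-knowledge proofs~\cite{GMW}. The relevance of balanced pattern counts to stability was pointed out by Mi\k{e}kisz~\cite{Mie}. Steps that amplify the cost of errors also alternate with steps that hide information in~\cite{BDLT}, where the hiding is done by a gauge symmetry.
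\item Section~\ref{sec:rg} integrates out the tiling errors exactly, one scale at a time. This is a contour renormalisation in the spirit of~\cite{GKK}. It uses the rectangles of Aizenman and Lebowitz~\cite{AL} and the truncated weights of Pirogov--Sinai theory~\cite{Zah,BK}.
\item Section~\ref{sec:forcing} closes the loop. The tiles compute their own free energy, thermal corrections included, and are allowed to exist only if it stays below $F$.
\end{itemize}

\section{Setting}\label{sec:setting}

\subsection{Partition Functions and Wang Tiles}

Logarithms are natural, and distances in the plane are in the supremum norm. Let $Z_\Lambda(\lambda)$ be the partition function on the torus $\Lambda$ of side $\ell$. For $T>0$, the variational principle~\cite{Ruelle} gives
\[
\psi=\lim_{\ell\to\infty}\psi_\Lambda,\qquad \psi_\Lambda:=\frac{T}{|\Lambda|}\log Z_\Lambda .
\]
The error is $O(1/\ell)$, which gives the doubly exponential bound mentioned above.

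A \emph{tileset} is a finite set of unit squares with coloured sides and possibly further labels. Adjacent tiles \emph{match} if their common side has the same colour in both. A pattern is \emph{valid} if all its adjacent tiles match.

\subsection{Cluster Expansions}

Consider a finite set of \emph{polymers} with a reflexive and symmetric incompatibility relation $\nsim$. Let $\mathcal Z$ be the sum, over the pairwise compatible families of polymers, of the product of their activities.

\begin{theorem}[Koteck\'y--Preiss~\cite{KP,Uel}]\label{thm:kp}
Let $\bar w,a\ge0$ satisfy $\sum_{Q'\nsim Q}\bar w(Q')e^{a(Q')}\le a(Q)$ for every polymer $Q$. Then the Taylor series of $\log\mathcal Z$ in the activities converges absolutely when these are bounded in modulus by $\bar w$. The polymers of each monomial form a connected set for $\nsim$. The absolute values of the monomials that contain a polymer incompatible with $Q$ sum to at most $a(Q)$.
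\end{theorem}

\section{Obstructions on the Free Energy}\label{sec:constraints}

The next statement is a form of the strong convexity of the pressure~\cite{GR,DN}. We prove it in order to record the dependence on $T$.

\begin{proposition}\label{prop:necessary}
A model is non-degenerate if and only if $\psi$ is admissible.
\end{proposition}

\begin{proof}
The function $\psi$ is a supremum of affine functions with bounded coefficients and non-negative slopes in $T$. Hence it is Lipschitz and non-decreasing in $T$.

For $v\in\R^{n+1}$, let $H_v$ be the sum over $\Lambda$ of the translates of $\sum_i v_i\varphi_i$. The second derivative of $\psi_\Lambda$ in the direction $(a,c)\in\R\times\R^n$ equals
\[
\frac{\operatorname{Var}(H_v)}{T|\Lambda|},\qquad v=\frac1T\,(a,\;Tc-ah),
\]
and $|v|$ is at least a constant times $|(a,c)|$. The direction of $v$ does not change along a line of direction $(a,c)$. In a degenerate model, some $H_v$ with $v\ne0$ is constant on every torus. Then $\psi$ is affine on a segment, and is not admissible.

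Now let the model be non-degenerate. The largest change of $H_v$ under a change of one symbol is a seminorm in $v$, the same on all large tori. If it vanishes, then $\sum_iv_i\varphi_i$ has the same integral for all periodic measures, hence by density for all invariant measures. So it is a norm.

Place in $\Lambda$ a positive density of boxes of fixed size, out of interaction range of each other, and large enough to realise this largest change. Given the symbols outside the boxes, the boxes are independent, and each pattern in a box has probability at least $e^{-C/T}$. Thus $\operatorname{Var}(H_v)\ge e^{-C'/T}|v|^2|\Lambda|$. The resulting convexity bound passes to the limit.
\end{proof}

\section{Constructing Balanced Simulating Tilesets}\label{sec:tiles}

From now on, $F$ is a fixed admissible and efficiently computable function. The construction depends on an integer $J_0$, which is always assumed to be large enough. Constants in $O(\cdot)$ may depend on $F$ and its algorithm, but not on $J_0$, on the level $k$, or on $\lambda$.

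\subsection{General Ideas of the Construction}

A tile of level $k+1$ is a square of $N_k\times N_k$ tiles of level $k$, and an error at level $k$ will cost an energy $J_k$. Each tile has a \emph{flavour}, which adds a bounded amount of energy, entropy and magnetisation. Each tile also carries a \emph{word}, shared with its neighbours, whose digits say how many tiles of each flavour are used at each level. An infinite word thus selects a phase, and we will arrange that the free energies of the allowed phases have $F$ as their envelope.

The integers $\gamma$ and $q$ below are absolute constants, fixed in Section~\ref{sec:masks}. Set
\begin{gather*}
s_k=\lceil J_k^{1/100}\rceil,\qquad J_{k+1}=s_kJ_k,\qquad M_k=s_k^2,\qquad r_k=M_k+2,\qquad W_k=qM_k+1,\\
N_k=3r_k\gamma qW_k,\qquad S_k=(r_kqW_k)^2-1,\qquad L_k=N_0\cdots N_{k-1},\qquad V_k=L_k^2 .
\end{gather*}
Then
\begin{equation}\label{eq:params}
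9M_k^2\le N_k=O(J_k^{1/25}),\qquad J_k/J_0\le V_k\le J_k^{10},\qquad S_k\ge N_k^2/(10\gamma^2).
\end{equation}

We identify affine functions of $\lambda$ with vectors of $\R^{n+2}$ through the basis $(1,T\log2,h_1,\dots,h_n)$. Choose an integer $A$ such that all affine functions supporting $F$ at interior points of $D$ have their coordinates in $[-A+1,A-1]$. Let $B=30A\gamma^2$. A \emph{flavour} is a vector $\eps\in\{0,\dots,B\}^{n+2}$. A \emph{word} of level $k$ is a sequence $m=(m_0,\dots,m_k)$ of \emph{digits} $m_j\in\{0,\dots,BS_j\}^{n+2}$. It takes $O(\log J_k)$ bits.

Words are filtered by an algorithmic \emph{test}, specified in Section~\ref{sec:test}. For now, we only need to know that the test of a word of level $k$ is stopped, and rejects, if it runs for more than $J_k^\theta$ steps. Here $\theta>0$ is a small absolute constant. Let $\M_k$ be the set of words of level $k$ all of whose non-empty prefixes pass the test, and let $\M_{-1}$ consist of the empty word.

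\begin{proposition}[Hierarchy]\label{prop:hierarchy}
There are tilesets $\A_k$, with $|\A_k|=J_k^{O(1)}$, and injective maps $\sigma_k$ from $\A_{k+1}$ to valid $N_k\times N_k$ patterns over $\A_k$, called \emph{macro-tiles}. Each tile of $\A_k$ has a flavour and a word in $\M_k$. All words of $\M_k$ occur, and matching tiles have the same word. Let $b\in\A_{k+1}$ have flavour $\eps$, and let $m\in\M_k$ be its word without the last digit. The following properties hold.
\begin{itemize}
\item[\textup{(H1)}] A valid ring of tiles around a rectangle with sides at most $M_k$ has exactly one valid filling.
\item[\textup{(H2)}] Two tiles of $\A_{k+1}$ match if and only if their macro-tiles do. In a valid rectangular pattern over $\A_k$, the occurrences of macro-tiles are exactly the complete cells of some $N_k\times N_k$ grid.
\item[\textup{(H3)}] A valid rectangular pattern is cut by a canonical grid into \emph{blocks} of side $3r_k$, and macro-tiles are unions of blocks. A block determines the tiles within distance $r_k$ of it. The multiset of blocks of $\sigma_k(b)$ is a multiset $\nu_{m,\eps}$ that depends only on $(m,\eps)$, and is defined for all such pairs.
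\item[\textup{(H4)}] The tiles of $\sigma_k(b)$ have word $m$. One of them has flavour $\eps$. Another $S_k$ of them have the flavours $\min(B,\max(0,m_k-B\iota))$, for $0\le\iota<S_k$, where the operations are coordinatewise. The rest have flavour $0$.
\item[\textup{(H5)}] The objects $\A_k$, $\sigma_k$ and $\nu_{m,\eps}$ can be computed in time $J_k^{O(1)}$.
\end{itemize}
\end{proposition}

The proof takes the rest of this section. We drop the index $k$ from the parameters.

\subsection{Layer 1: Simulating the Next Level}

Tiles of $\A_k$ have binary codes of a fixed length $O(\log J_k)$, in which the four colours appear as fields. We describe $\A_k$ in terms of the text of a program $\Pi$, which takes $J_0$, a level and a string as input. The program $\Pi$ is determined at the end of the section.

Fix $m\in\M_k$ and a flavour $\eps$. Call a string $b$ \emph{acceptable} if $\Pi$ accepts it at level $k+1$, its flavour is $\eps$, and its word extends $m$. We use the standard layout of~\cite[Section~2.2]{DRS}, in which wires carry bits from the sides of a square to the space-time diagram of a fixed deterministic universal machine. It gives a fixed alphabet $\Sigma\ni0$ and non-empty sets $\Theta_{ij}\subseteq\Sigma^4$, for $0\le i,j<W$, with the following properties. A \emph{module} is a valid $W\times W$ pattern whose tile at $(i,j)$ lies in $\Theta_{ij}$.
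\begin{itemize}
\item The set $\Theta_{ij}$ is computable in time $(\log J_k)^{O(1)}$ from $J_0,k,i,j,m,\eps$ and the text of $\Pi$.
\item If the machine decides acceptability within $W/4$ steps, then modules are in bijection with acceptable strings.
\item The outer colours of a module are $0$, except at positions called \emph{ports}. These avoid the corners, and are the same on opposite sides. At a port, $\Theta_{ij}$ consists of two straight wire tiles. On each side, the \emph{code ports} spell $b$, and the \emph{colour ports} spell the colour of $b$ on that side.
\end{itemize}

Now repeat the array $(\Theta_{ij})$ periodically on $0\le i,j<qW$, which gives $q\times q$ modules. To \emph{shut} a port is to replace the outer colour of its two tiles by $0$. Shut the colour ports between modules, and the code ports on the boundary of the large square.

All modules in a solution of this larger system contain the same string $b$. So solutions are again in bijection with acceptable strings, and two solutions match if and only if the corresponding colours agree. In a solution, the $q^2$ modules differ only in the outer colours of their ports. At a left or right port, both the tile and the set $\Theta_{ij}$ are constant along each column of modules. At a top or bottom port, they are constant along each row.

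\subsection{Layer 2: Masking the Computation}\label{sec:masks}

Identify $\Sigma$ with a cyclic group. Let $\Gamma=\Sigma\times\Sigma\times\mathrm{Sym}(\Sigma^4)$ and $q=|\Gamma|^2$. Fix a de Bruijn cycle $(\alpha_u,\alpha'_u,\pi_u)_{u\in\Z/q\Z}$, in which each element of $\Gamma^2$ occurs once as a pair of consecutive terms. At position $(i,j)$, put $u=i+j\bmod q$ and use the mask
\[
a_u=(\alpha_{u-1},\alpha_u,\alpha'_{u-1},\alpha'_u)
\]
on the left, right, bottom and top colours. The two ends of an edge use the same mask. As $u$ runs over $\Z/q\Z$, the pair $(a_u,\pi_u)$ is equidistributed on $\Sigma^4\times\mathrm{Sym}(\Sigma^4)$.

Replace each position by a $\gamma\times\gamma$ square, with $\gamma$ large enough to draw the following four components and the wires between them.
\begin{itemize}
\item The \emph{core}, at the centre, holds some $\hat c\in\Sigma^4$. It sends the four entries to the four sides along wires called \emph{arms}.
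\item The \emph{register}, in the upper right quadrant, holds a flavour $\eps$ and coordinates $(i,j)$ modulo $qW$. It sends the permutation $\tilde\pi=\pi_u(\,\cdot-a_u)$ to the converter, and the set $\pi_u(\Theta_{ij})$ to the checker.
\item The \emph{converter} holds only the permutation it receives and the value $\hat c$ of the core. It sends $\tilde\pi(\hat c)$ to the checker.
\item The \emph{checker} holds only the set and the element it receives, and requires that the element belong to the set.
\end{itemize}
The converter and the checker lie between the core and the register. Together, the components enforce $\hat c=c+a_u$ with $c\in\Theta_{ij}$.

Each register is linked to the register on its left by two wires, which cross the upper arm. It is linked to the register below by two wires, which cross the right arm. In each pair, one wire carries $i$ and the other carries $j$, and the registers check that their coordinates are consecutive. The pair is omitted if the arm it would cross is the outer arm of a port. The horizontal wire carrying $i$ also carries $\eps$ unless $i=0$, and the vertical wire carrying $j$ also carries $\eps$ unless $j=0$. There are no other crossings. The registers of any rectangle of modules form a connected network.

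The \emph{view} of a cell is the value held by its component or wire. At a crossing it is the pair of values, and elsewhere it is empty. Let $\B_k$ be the tileset whose tiles consist of a word $m\in\M_k$, a position modulo $\gamma W$, and a view allowed at that position. In particular, the coordinates of a register must agree modulo $W$ with its position. The colours enforce equal words, consecutive positions, and the rules above.

Each acceptable $b$ thus gives a valid square of side $\gamma qW$ over $\B_k$. Conversely, in a valid rectangular pattern, the registers of the complete modules have consistent coordinates, and so define a grid of step $\gamma qW$. In a complete cell of this grid they share a flavour, and removing the masks gives a solution of the system of Layer~1.

\begin{lemma}[Balance]\label{lem:balance}
The multiset of tiles of $\B_k$ in the square representing $b$ depends only on $(m,\eps)$.
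\end{lemma}

\begin{proof}
Fix a position modulo $\gamma W$, and consider its $q^2$ views. Since $W\equiv1\bmod q$, the index $u$ takes each value once along every row and every column of modules.

Views in registers, and in wires leaving registers away from crossings, do not involve $b$.

For the core, the converter, the checker, and the remaining wires away from crossings, group the modules by columns. If the position belongs to a top or bottom port, group them by rows instead. Within a group, $c$ and $\Theta_{ij}$ are constant. Hence $(c+a_u,\tilde\pi)$ is equidistributed on $\Sigma^4\times\mathrm{Sym}(\Sigma^4)$, whatever $c$ is. All these views are functions of this pair, except that of the checker. The latter is $(\pi_u(c),\pi_u(\Theta_{ij}))$, which is equidistributed among the pairs made of an element and a set of size $|\Theta_{ij}|$ containing it.

At a crossing, the unmasked colour of the arm is the same in all modules. If the crossing wire carries $i$, then along a column of modules its value is constant and the masked colour is equidistributed. If it carries $j$, the same holds along a row.
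\end{proof}

The proof describes the multiset explicitly in terms of $m$ and $\eps$. We use this description as its definition, even when no acceptable string exists.

\subsection{Layer 3: Inflating the Tiles}

Replace each tile $t\in\B_k$ by a \emph{block} of side $3r$, divided into nine \emph{zones} of side $r$. The content of the central zone is $t$. The content of a side zone is the corresponding colour of $t$. Corner zones have no content.

A tile of $\A_k$ consists of a word in $\M_k$, a position modulo $3r$, and a content of the type required by its zone. In a central zone, the word must be that of $t$. The colours require equal words, consecutive positions, and equal contents within a zone. They also require that each side zone agree with the adjacent central zone, and with the facing side zone of the next block. Let $\sigma_k(b)$ be the inflation of the square representing $b$.

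A block determines the zones that surround it. With Layer~2 and Lemma~\ref{lem:balance}, this gives (H2) and (H3).

For (H1), the rectangle together with its ring has sides at most $r$, so it meets at most two zones in each direction. The ring meets each of these zones in a connected set, and crosses each interface between them. It therefore determines the word, the positions and the content of each zone, and these contents are compatible.

For (H4), single out one cell in each register. The central zones of the corresponding blocks contain $S_k+1$ tiles of the macro-tile. Each of them knows its position in the macro-tile, as well as $\eps$ and $m_k$. Give them the flavours listed in (H4), in lexicographic order, and give flavour $0$ to all other tiles.

\subsection{Closing the Self-Reference}

By Kleene's recursion theorem, we can take for $\Pi$ the program which, at level $k$, checks that its input is the code of a tile of $\A_k$ as just described. This check uses the text of $\Pi$, but does not run it at level $k+1$. Apart from the $k+1$ clocked tests, it takes time $(\log J_k)^{O(1)}$. So $\Pi$ halts within $J_k^{2\theta}$ steps, whatever the tests do.

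The universal machine has polynomial overhead, and $W_k\ge J_k^{1/50}$. For $\theta$ small enough, it therefore decides acceptability within $W_k/4$ steps. Property (H5) follows by enumeration, and Proposition~\ref{prop:hierarchy} is proved.\qed

\subsection{The Model}\label{sec:model}

Write the flavour of $a\in\A_0$ as $(\eps_0,\dots,\eps_{n+1})$. The alphabet $\A$ contains $2^{\eps_1}$ copies of $a$. Each copy has energy $A-\eps_0$, and the observable $\varphi_i$ takes on it the value $\eps_{i+1}-A$. Each pair of adjacent tiles that do not match has energy $4J_0$.

Let $v=(-A,0,-A,\dots,-A)$. After summing over the copies, a tile of flavour $\eps$ has Boltzmann weight $\exp((v+\eps)(\lambda)/T)$, where $v+\eps$ is read as an affine function.

\section{Renormalisation of the Partition Function}\label{sec:rg}

In this section $T>0$, and all weights are $C^2$ functions of $\lambda$.

\subsection{Norms}

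We normalise with smooth approximations $F_k$ of $F$. Take a dyadic grid whose step is a small constant times $1/V_k$. At each grid point, evaluate $F$ at the nearest point of $D$ to that precision, and combine the values with the cubic B-spline partition of unity. This gives an explicit piecewise polynomial $F_k$ with $|F_k-F|\le1/V_k$ and with derivatives of order at most two bounded by $O(V_k^2)$.

At a given $\lambda$, let
\[
\|f\|_k=\sum_{|\alpha|\le2}\big(T^2J_k^{-32}\big)^{|\alpha|}\,\frac{|\partial^\alpha f(\lambda)|}{\alpha!}.
\]
This seminorm is submultiplicative and non-increasing in $k$. If $G$ and its derivatives of order at most two are bounded by $J_k^{31}$, then
\begin{equation}\label{eq:jet}
\|e^{G/T}\|_k\le2\,e^{G(\lambda)/T}.
\end{equation}
We put $\delta_k=e^{-2J_k/T}$.

\subsection{States and Holes}

View $\Lambda$ as the continuous torus $(\R/\ell\Z)^2$. A \emph{$k$-state} is a set of tiles of $\A_k$, drawn as closed squares of side $L_k$ with integer corners and disjoint interiors. We require that two tiles sharing a segment share a whole side and match along it. The \emph{holes} of the state are the connected components of the closure of the uncovered set. Tiles separated by a hole need not lie on a common grid. However, if a rectangle meets no hole, the tiles meeting its interior form a valid rectangular pattern.

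A hole $X$ is always considered together with the tiles that touch it. Let $\langle X\rangle_k$ be the least number of squares of side $L_k$, with integer corners, that cover $X$. Such a square contains the lower left unit cell of at most one tile. Hence tiles can be placed in a region covered by $\mu$ such squares in at most
\begin{equation}\label{eq:count}
(1+V_k|\A_k|)^\mu=J_k^{O(\mu)}
\end{equation}
ways.

\begin{definition}
A \emph{representation of level $k$} consists of functions $g_k(m,\eps)$ of $\lambda$, indexed by $m\in\M_{k-1}$ and flavours $\eps$, and of functions $K_k(X)\ge0$, indexed by holes, such that on every large torus
\begin{equation}\label{eq:rep}
Z_\Lambda=e^{|\Lambda|F_k/T}\sum_{k\text{-states}}\ \prod_{\text{tiles }a}I_k(a)\prod_{\text{holes }X}K_k(X),
\qquad \|K_k(X)\|_k\le e^{-J_k\langle X\rangle_k/T}.
\end{equation}
Here $I_k(a)=\exp\big((g_k(m,\eps)-V_kF_k)/T\big)$, where $\eps$ is the flavour of $a$ and $m$ is its word without the last digit. We require $K_k$ to be translation-invariant and, on holes of any given diameter, to be the same for all large tori.
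\end{definition}

\begin{lemma}\label{lem:base}
There is a representation of level $0$ with $g_0(\emptyset,\eps)=v+\eps+T\log(1-\delta_0)$.
\end{lemma}

\begin{proof}
In a configuration, call a site \emph{sound} if its four edges match. Keep each sound site with probability $1-\delta_0$, independently, and discard all other sites. The kept sites form a $0$-state. Given this state, the sum over the remaining tiles factorises over the holes, which defines $K_0\ge0$. Each site of a hole either carries a factor $\delta_0$ or is an end of a mismatched edge. So $\|K_0(X)\|_0\le(|\A_0|e^{(O(1)-2J_0)/T})^{\langle X\rangle_0}$.
\end{proof}

For $m'\in\M_{k-1}$, a word $m=(m',m_k)$ and a flavour $\eps$, let $G_k(m,\eps)$ be the sum of $g_k(m',\eps')$ over the $N_k^2$ flavours $\eps'$ listed in (H4). Let $C_1=10(n+2)(A+B)$.

\begin{theorem}[Renormalisation]\label{thm:rg}
Consider a representation of level $k$ such that, for all arguments and all $\lambda$:
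\begin{itemize}
\item[\textup{(a)}] $g_k(m,\eps)\le V_kF+C_1$,
\item[\textup{(b)}] $|g_k(m,\eps)-g_k(m,\eps')|\le C_1$,
\item[\textup{(c)}] $|\partial^\alpha g_k(m,\eps)|\le C_1V_k$ for $|\alpha|\le2$.
\end{itemize}
Then there is a representation of level $k+1$ with
\begin{equation}\label{eq:recursion}
g_{k+1}(m,\eps)=G_k(m,\eps)+R_k(m,\eps),\qquad |\partial^\alpha R_k(m,\eps)|\le e^{-J_k/(5T)}\quad\text{for }|\alpha|\le2 .
\end{equation}
\end{theorem}

Note that (a) is one-sided: at a given $\lambda$, most words are far from optimal. The proof takes the next four subsections. We drop the index $k$, and use a prime for level $k+1$, except that $\delta$ stands for $\delta_{k+1}$.

\subsection{Patching the Small Holes}

Call a rectangle \emph{small} if its sides are at most $ML$, and let $|Q|$ be the longer side of $Q$ divided by $L$. The \emph{frames} of a state are defined inductively. The bounding box of a hole is a frame if it is small. The bounding box of two intersecting frames is a frame if it is small. The holes inside a frame $Q$ project onto each of its sides, so their values $\langle X\rangle$ sum to at least $|Q|$.

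The \emph{hull} of the state is the union of its holes and frames. An \emph{island} is a component of the hull that is a frame. A state is \emph{reduced} if it has no islands. For each hole $X$, fix a cover by $\langle X\rangle$ squares, which we call \emph{charges}.

\begin{lemma}\label{lem:charges}
In a reduced state, every point of the hull is within distance $2ML$ of at least $M/2$ charges.
\end{lemma}

\begin{proof}
Suppose first that the point is within $ML$ of a point $z$ of a hole of diameter greater than $ML$. This hole joins $z$ to the boundary of the ball of radius $ML/2$ around $z$, so at least $M/2$ of its charges meet that ball.

Otherwise, the point lies in a maximal frame $Q$ that meets no such hole. Since $Q$ is not an island, it meets a frame $Q'\not\subseteq Q$. By maximality, the bounding box of $Q\cup Q'$ has a side longer than $ML$. The holes in $Q\cup Q'$ project onto this side, so they have more than $M$ charges.
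\end{proof}

Let $Q$ be an island. A thin annulus around $Q$ meets no hole, so the tiles covering it lie on one grid. Each side of $Q$ contains a boundary segment of a hole, so $Q$ is aligned with this grid. Thus $Q$ is surrounded by a valid ring, which lies outside all islands. By (H1), we can replace the content of $Q$ by its unique valid filling.

Frames are built from intersecting pieces only. So each component of the hull is generated by the holes it contains, and patching all islands leaves a reduced state. Conversely, every state is obtained exactly once as follows. Choose a reduced state $x$. Choose pairwise disjoint small rectangles that are unions of tiles of $x$ and are disjoint from its hull. Finally, \emph{refill} each such rectangle $Q$, keeping its ring, so that the holes inside have hull $Q$. Put
\begin{equation}\label{eq:Khat}
\hat K(Q)=\sum_{\text{refills}}\ \prod_aI(a)\prod_XK(X),\qquad I(Q)=\prod_{a\in x,\ a\subseteq Q}I(a).
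\end{equation}
By (a), (c) and~\eqref{eq:jet}, we have $\|I(a)\|\le e^{O(1)/T}$. With~\eqref{eq:count}, this gives
\[
\|\hat K(Q)\|\le\exp\big((J^{1/10}-J|Q|)/T\big).
\]

\subsection{Summing over the Small Holes}

The ratio $\hat K(Q)/I(Q)$ need not be small, because $I(Q)$ can be tiny. Fix a piecewise polynomial $C^2$ function $\chi:\R\to[0,1]$ with rational coefficients and knots, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Let
\begin{equation}\label{eq:cutoff}
\chi_Q=\chi\big(8T\log I(Q)/J\big),\qquad w(Q)=\chi_Q\hat K(Q)/I(Q),\qquad U(Q)=(1-\chi_Q)\hat K(Q).
\end{equation}
Both $\chi_Q$ and $1-\chi_Q$ have norm at most $2$. The first has norm zero unless $I(Q)>e^{-J/(4T)}$. The second has norm zero unless $I(Q)<e^{-J/(8T)}$. Hence
\[
\|w(Q)\|\le e^{-2J|Q|/(3T)},\qquad\|U(Q)\|\le e^{-J/(2T)}.
\]

Expand $\hat K(Q)=w(Q)I(Q)+U(Q)$, and let $\U$ be the family of rectangles for which the second term is chosen. The sum in~\eqref{eq:rep} becomes
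\[
\sum_{x,\U}\ \mathcal Z(x,\U)\prod_XK(X)\prod_{Q\in\U}U(Q)\prod_{a\not\subseteq\bigcup\U}I(a).
\]
Let $E$ be the union of the hull of $x$ and the rectangles of $\U$. Then $\mathcal Z(x,\U)$ is the partition function of pairwise disjoint small rectangles, made of tiles disjoint from $E$, with activities $w\ge0$.

For a set $Y$ of tiles disjoint from $E$, let $\mathcal Z(Y)\ge1$ be the same partition function restricted to rectangles made of tiles of $Y$. Define
\begin{equation}\label{eq:omega}
\omega(Y)=\sum_{Y_1\subseteq Y}(-1)^{|Y\setminus Y_1|}\log\mathcal Z(Y_1),\qquad\text{so that}\qquad\log\mathcal Z(x,\U)=\sum_Y\omega(Y).
\end{equation}
The value $\omega(Y)$ depends only on $Y$ and the tiles touching it. It is the sum of the monomials of the cluster expansion whose rectangles have union $Y$. In particular, we only need to consider sets $Y$ with connected union.

Let $\size(Y)$ be the least value of $\sum|Q|$ over the families of small rectangles with union $Y$. A small rectangle meets $O(M^4)$ others. So Theorem~\ref{thm:kp} applies with $\bar w(Q)=\|w(Q)\|e^{J|Q|/(3T)}$ and $a(Q)=e^{-J/(4T)}$. Since the norm is submultiplicative, for every tile $a$ we obtain
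\begin{equation}\label{eq:kp}
\sum_{Y\ni a}\|\omega(Y)\|\,e^{J\size(Y)/(3T)}\le e^{-J/(4T)}.
\end{equation}

Call $Y$ \emph{short} if its diameter is at most $ML$, and \emph{long} otherwise. Let $\Omega(a)$ be the sum of $\omega(Y)$ over the short sets whose lexicographically first tile is $a$. If $a$ is at distance more than $5rL$ from $E$, then by (H3), $\Omega(a)$ is determined by the block containing $a$ and the position of $a$ in it. For a block $t$, let $\Omega(t)$ be the sum of these values over its tiles. We define
\begin{equation}\label{eq:R}
R(m,\eps)=T\sum_{t\in\nu_{m,\eps}}\Omega(t)+T\log(1-\delta).
\end{equation}
By~\eqref{eq:kp}, its derivatives of order at most two are $O(J^{65}T^{-4}e^{-J/(4T)})$. This is the bound in~\eqref{eq:recursion}.

\subsection{Passing to the Next Level}

Call a macro-tile occurring in $x$ \emph{clean} if its distance to $E$ exceeds $L'$. Let $\mathcal C$ be the set of clean macro-tiles. By (H2), a macro-tile that intersects a clean one lies on the same grid. Hence every subset of $\mathcal C$ is a $(k+1)$-state.

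The \emph{shadow} $\sh Y$ of a long set is the set of clean macro-tiles that it intersects. In a family of small rectangles with union $Y$, those within distance $ML$ of a given point of $Y$ have $\sum|Q|\ge M/2$. Each rectangle is that close to $O(1)$ clean macro-tiles. Thus $|\sh Y|=O(\size(Y)/M)$. Let $f_Y=e^{\omega(Y)}-1$. Since $J'/M=J/s$, the bound~\eqref{eq:kp} gives
\begin{equation}\label{eq:long}
\sum_{\text{long }Y\ni a}\|f_Y\|'\,\big(e^2\|\delta^{-1}\|'\big)^{|\sh Y|}\le2e^{-J/(4T)} .
\end{equation}

Write $\exp\sum_{\text{long}}\omega(Y)=\sum_{\Y}\prod_{Y\in\Y}f_Y$, where $\Y$ ranges over families of long sets, and let $\sh\Y$ be the union of their shadows. Multiply each term by
\[
1=\sum_{y\subseteq\mathcal C\setminus\sh\Y}(1-\delta)^{|y|}\,\delta^{|\mathcal C\setminus(y\cup\sh\Y)|}.
\]
This random deletion is what will make the new weights non-negative. We now fix the $(k+1)$-state $y$, and sum over everything else.

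The closed ball of radius $L'$ around a point of $E$ meets no clean macro-tile, so it lies in a single hole of $y$. A pair $(x,\U)$ contributes exactly when $x$ contains the macro-tiles of $y$ and, in each hole $X'$ of $y$, the set $E\cap X'$ is at distance more than $L'$ from the boundary of $X'$. The holes and frames of $x$, the rectangles of $\U$, the clean macro-tiles outside $y$, and the sets of $\Y$ with their shadows and neighbouring tiles, each lie in a single hole of $y$. So these data can be chosen independently in each hole.

Moreover, for $a\subseteq X'$, the value $\Omega(a)$ depends only on the data in $X'$. Indeed, if $a$ is within $5rL$ of $E$, everything it depends on lies in one of the balls above. Otherwise it is determined by the block of $a$, which lies in $X'$.

The sum therefore factorises. By (H3), (H4) and~\eqref{eq:R}, a tile $b$ of $y$ receives the factor
\[
(1-\delta)\prod_{a\in\sigma(b)}I(a)e^{\Omega(a)}=\exp\big((g_{k+1}(m,\eps)-V'F_k)/T\big).
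\]
After changing the normalisation from $F_k$ to $F_{k+1}$, we obtain the identity in~\eqref{eq:rep} at level $k+1$, with
\begin{equation}\label{eq:Knew}
K'(X')=e^{\operatorname{area}(X')(F_k-F_{k+1})/T}\sum_{(x,\U)\text{ in }X'}\delta^{c}\,\Xi\ \prod_XK(X)\prod_{Q\in\U}U(Q)\prod_{a\not\subseteq\bigcup\U}I(a)e^{\Omega(a)} .
\end{equation}
Here the products run over objects in $X'$, and $c$ is the number of clean macro-tiles in $X'$. Also,
\[
\Xi=\sum_{\Y}\delta^{-|\sh\Y|}\prod_{Y\in\Y}f_Y ,
\]
where the sum runs over families of long sets in the interior of $X'$. The formula is translation-invariant and involves only the content of $X'$. For later use, inclusion--exclusion over the sets $y'$ of clean macro-tiles in $X'$ gives
\begin{equation}\label{eq:moebius}
\delta^c\,\Xi=\sum_{y'}(\delta-1)^{|y'|}\exp\Big(\sum_{Y:\ \sh Y\cap y'=\emptyset}\omega(Y)\Big),
\end{equation}
with $Y$ ranging over the same long sets.

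\subsection{Bounds on the New Weights}

\begin{lemma}
We have $K'(X')\ge0$, and every term of~\eqref{eq:Knew} is non-negative.
\end{lemma}

\begin{proof}
It suffices to show that $\Xi>0$. Sets with empty shadow contribute the positive factor $\prod e^{\omega(Y)}$. Group the other members of $\Y$ into families connected through intersecting shadows. This writes the rest of $\Xi$ as the partition function of disjoint subsets $S\subseteq\mathcal C$, with real activities $\zeta(S)$.

For $\beta\in\mathcal C$, sum $\prod_Y|f_Y|(e/\delta)^{|\sh Y|}$ over the empty family and the connected families of at most $i$ sets whose shadow contains $\beta$. Let $\xi_i$ be the largest of these sums, so $\xi_0=1$. Removing the sets whose shadows contain $\beta$ leaves smaller connected families, each attached to a different element of the removed shadows. Hence, if $\xi_i\le e$, then by~\eqref{eq:long}
\[
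\xi_{i+1}\le\max_\beta\prod_{Y:\ \beta\in\sh Y}\Big(1+|f_Y|(e\xi_i/\delta)^{|\sh Y|}\Big)\le\exp\big(2(N+2)^2e^{-J/(4T)}\big)\le2 .
\]
Therefore $\sum_{S\ni\beta}|\zeta(S)|e^{|S|}\le1$. Theorem~\ref{thm:kp} applies with $a(S)=|S|$, and the partition function is the exponential of a real series.
\end{proof}

\begin{lemma}
We have $\|K'(X')\|'\le e^{-J'\mu/T}$, where $\mu=\langle X'\rangle_{k+1}$.
\end{lemma}

\begin{proof}
Fix a term of~\eqref{eq:Knew}. Let $P$ be a maximal set of points of $E\cap X'$ at mutual distances greater than $L'$.

Consider a point of $X'$ that lies in no clean macro-tile. We claim that it is within $2L'$ of $E\cap X'$. This is clear if it is within $L'$ of $E$. Otherwise, by (H2), it lies in a macro-tile. This macro-tile is not clean and overlaps no clean one, so it is contained in $X'$. It meets a ball of radius $L'$ centred in $E$, and this ball is in $X'$ as well. This proves the claim, and it follows that
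\[
\mu\le c+49|P| .
\]

By~\eqref{eq:params}, the balls of radius $3M^2L$ around the points of $P$ are disjoint. We show that the objects in the ball around $z\in P$ contribute a factor at most $e^{-MJ/(2T)}$.

Suppose that $z$ is within $M^2L$ of the hull of $x$. By Lemma~\ref{lem:charges}, the ball contains $M/2$ charges, and each accounts for a factor $e^{-J/T}$ in the bound on $\prod\|K(X)\|$.

Otherwise, $z$ lies in some $Q\in\U$, and $Q$ lies in a valid rectangular pattern of at least $M^4$ tiles inside the ball. Unless the term has norm zero, some tile of $Q$ has $T\log I(a)<-J/(8M^2)$. All tiles of the pattern have the same word. So, by (b), they all satisfy $\|I(a)e^{\Omega(a)}\|\le e^{-J/(10M^2T)}$. A tile inside a rectangle of $\U$ does not appear in the last product of~\eqref{eq:Knew}, but its share of the bound on $\|U\|$ is at most $e^{-J/(2M^2T)}$. The pattern thus contributes at most $e^{-M^2J/(10T)}$.

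There are $J^{O(N^2\mu)}$ terms, by~\eqref{eq:count} and since each tile is the lower left tile of at most $M^2$ small rectangles. By (a), \eqref{eq:jet} and~\eqref{eq:long}, the prefactor, the factor $\Xi$ and the remaining tiles contribute at most $e^{O(N^2\mu)/T}$. Altogether,
\[
T\log\|K'(X')\|'\le J^{1/10}\mu-\min\big(2J'c+\tfrac12MJ|P|\big)\le J^{1/10}\mu-2J'\mu ,
\]
where the minimum is over the terms, and we used $MJ=sJ'\ge196J'$.
\end{proof}

This completes the proof of Theorem~\ref{thm:rg}.

\section{Forcing a Prescribed Free Energy to Appear}\label{sec:forcing}

\subsection{Computing the Thermal Corrections}

\begin{lemma}\label{lem:compute}
Fix $\theta'>0$, and let $J_0$ be large enough. Suppose that Theorem~\ref{thm:rg} applies at levels $0,\dots,j$, and let $p\ge J_j/5$. At a rational $\lambda$ with $O(p)$ bits, $R_j(m,\eps)$ can be computed within $e^{-p}$ in time $e^{\theta'p}$.
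\end{lemma}

\begin{proof}
If $J_j\ge5pT$, return $0$. Otherwise, put $\mu_i=10pT/J_i\ge2$ for $i\le j$. A hole of level $i$ that meets more than $9\mu_i$ cells of the grid $L_i\Z^2$ has $K_i(X)\le e^{-10p}$, and we replace its weight by $0$. Up to translation, the other holes can be listed in time $J_i^{O(\mu_i)}$. We tabulate their weights and the values $g_i$, level by level, and finally compute $R_j$.

At level $0$, each entry is a sum of at most $|\A_0|^{9\mu_0}$ explicit terms. The entries of level $i+1$, and $R_i$, are obtained from those of level $i$ by the finite formulas \eqref{eq:recursion}--\eqref{eq:omega}, \eqref{eq:R}, \eqref{eq:Knew} and~\eqref{eq:moebius}. These consist of a bounded number of nested operations of the following kinds:
\begin{itemize}
\item sums of $J_i^{O(N_i^2\mu_i)}$ terms;
\item products of $O(N_i^2\mu_i)$ factors, all of whose subproducts are at most $e^{O(N_i^2\mu_i)/T}$ in modulus;
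\item exponentials of numbers at most $O(N_i^2\mu_i)/T$, and logarithms of numbers at least $1/2$;
\item the map $u\mapsto\chi(8u/J_i)e^{-u/T}$, applied to $u=T\log I(Q)$, which is a sum of values $g_i-V_iF_i$. It is used at one depth only.
\end{itemize}
By~\eqref{eq:params}, $N_i^2\mu_i\log J_i/T=O(pJ_i^{-1/2})$. So the number of operations, and their Lipschitz constants near the true values, are at most $\exp(O(pJ_i^{-1/2}))$. The last map has an additional factor $e^{J_i/(4T)}$ in its Lipschitz constant.

Over all levels, errors are amplified by at most
\[
\exp\Big(O(p)\sum_iJ_i^{-1/2}+\sum_{i\le j}\frac{J_i}{4T}\Big)\le e^{4p}.
\]
Working with precision $e^{-10p}$ is therefore enough. Since $J_i\le5p$, the objects of (H5) and the values $F_i(\lambda)$ take time $p^{O(1)}$. The total time is $p^{O(1)}\exp(O(pJ_0^{-1/2}))$, which is at most $e^{\theta'p}$ because $p\ge J_0/5$.
\end{proof}

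\subsection{The Test}\label{sec:test}

For a word $m$ of level $k$ whose proper prefixes have passed the test, we want to estimate
\[
\Delta(m)=\max_D\big(G_k(m,0)-V_{k+1}F\big),
\]
where the functions are extended to $T=0$ by continuity. The test is the following algorithm.

Let $p=\lceil20\log J_k\rceil$. To evaluate $G_k(m,0)-V_{k+1}F$ at a point, compute $F$ and $g_0$ within $e^{-p}$. For each $j<k$, run the procedure of Lemma~\ref{lem:compute} for $R_j$ if $J_j\le5p$, and use $0$ otherwise. Combine the results through~\eqref{eq:recursion}, obtaining the multiplicities of the flavours in (H4) by arithmetic. Maximise by nested ternary search, with $O(\log J_k)$ rounds for each variable. Accept if the result is at most $2(n+2)+\frac12$.

This algorithm calls $\Pi$ at lower levels to list their tilesets. Since it is clocked, the construction of Section~\ref{sec:tiles} is well defined before we know that the test is correct. Let $\eta=e^{-J_0/(6T)}$.

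\begin{proposition}\label{prop:induction}
Theorem~\ref{thm:rg} applies at every level, and for every $k$ the following hold.
\begin{enumerate}
\item The function $g_k(m,\eps)-g_k(m,\eps')-(\eps-\eps')$ and its first derivatives are bounded by $\eta$.
\item The function $G_k(m,0)-V_{k+1}F$ is concave on $D$.
\item The test accepts $m$ if $\Delta(m)\le2(n+2)$, and rejects it if $\Delta(m)>2(n+2)+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction, starting from Lemma~\ref{lem:base}. Suppose that everything holds below level $k$.

By (H4), changing the flavour of a tile changes the flavour of exactly one tile at each lower level. So the function in item~1 is a sum of differences of two values of $R_j$, one for each $j<k$. This gives item~1 and hypothesis (b).

Unfolding~\eqref{eq:recursion}, $g_k$ is a sum of $V_k$ affine functions $v+\eps$, plus a function whose derivatives of order at most two are bounded by $V_k\eta$. This gives (c). Hypothesis (a) is immediate for $k=0$. For $k\ge1$, it follows from item~3 at level $k-1$, from~\eqref{eq:recursion} and from item~1.

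On $\{t\le T\le2t\}$, the Hessian of $G_k(m,0)$ has norm at most $(n+1)V_{k+1}e^{-J_0/(12t)}$, which is less than $V_{k+1}e^{-C_F/t}$. Since $F$ is admissible, item~2 follows.

In the test, each error $e^{-p}$ is multiplied by at most $V_{k+1}\le J_k^{11}$. So each evaluation is correct within $1/J_k$. For a concave function, one round of ternary search lowers the maximum by at most twice the evaluation error. Partial maxima of a concave function are concave, and the Lipschitz constant is $O(V_{k+1})$. Hence the search finds $\Delta(m)$ within $(\log J_k)^{O(1)}/J_k\le\frac12$, using $(\log J_k)^{O(1)}$ evaluations. With $\theta'$ small enough, and since $F$ is efficiently computable, this takes fewer than $J_k^\theta$ steps. The clock does not intervene, and item~3 holds.
\end{proof}

\subsection{Tangent Words}

The test keeps every phase below $F$. We now show that, at each point, some phase reaches $F$.

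\begin{proposition}\label{prop:tangent}
For each interior point $\lambda_0$ of $D$, there is an infinite sequence of digits $(m_k)$ such that, for all $k$ and $\eps$, the word $m_{<k}=(m_0,\dots,m_{k-1})$ is in $\M_{k-1}$ and
\[
g_k(m_{<k},\eps)(\lambda_0)\ge V_kF(\lambda_0)-O(1).
\]
\end{proposition}

\begin{proof}
Let $[f]\in\R^{n+2}$ denote the affine function tangent to $f$ at $\lambda_0=(T,h)$. Let $f^*$ be an affine function supporting $F$ at $\lambda_0$, and put $\kappa=\sqrt\eta$. By admissibility with $t=T/2$, the slope of $f^*$ in the temperature is at least $Te^{-2C_F/T}\ge2\kappa$. We choose the digits inductively so that
\[
u_k:=[g_k(m_{<k},0)]-V_kf^*\in[-2A,-\kappa]^{n+2}.
\]
This holds for $u_0=v-f^*+O(\eta)$. By item~1 of Proposition~\ref{prop:induction}, it implies the claimed inequality.

For a possible next digit $z$, write
\[
[G_k((m_{<k},z),0)]-V_{k+1}f^*=N_k^2u_k+z+\rho(z).
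\]
Then $\rho(0)=0$. Increasing one coordinate of $z$ by one increases the same coordinate of a single flavour by one. By item~1, this changes $\rho$ by $O(\eta)$. Extend $\rho$ to the cube $[0,BS_k]^{n+2}$ by multi-affine interpolation. The extension is $O(\eta)$-Lipschitz, and is bounded by $O(\eta)N_k^2$.

Consider the map $z\mapsto-N_k^2u_k-2\kappa(1,\dots,1)-\rho(z)$. Its coordinates lie between $N_k^2(\kappa-O(\eta))-2\kappa\ge0$ and $3AN_k^2\le BS_k$. It is thus a contraction of the cube. Let $m_k$ be its fixed point, rounded down. Then
\[
f:=[G_k(m_{<k+1},0)]-V_{k+1}f^*\in\big[-\tfrac32,-\tfrac32\kappa\big]^{n+2}.
\]
The concave function $G_k(m_{<k+1},0)-V_{k+1}F$ equals $f$ at $\lambda_0$, and is at most $f+o(|\lambda-\lambda_0|)$ nearby. So it is at most $f$ on all of $D$. Hence $\Delta(m_{<k+1})\le2(n+2)$, and the word is accepted. Finally, $u_{k+1}=f+O(\eta)$ lies in the required cube.
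\end{proof}

\subsection{Realisation of the Free Energy}

\begin{theorem}\label{thm:realisation}
For $J_0$ large enough, the model of Section~\ref{sec:model} satisfies $\psi=F$ on $D$.
\end{theorem}

\begin{proof}
Both functions are continuous, so we may fix an interior point $\lambda$. We also fix a level $k$.

In~\eqref{eq:rep}, we have $K_k\le1$ and $I_k\le e^{O(1)/T}$. By~\eqref{eq:count}, letting $\ell\to\infty$,
\[
\psi\le F_k+O(\log J_k)/V_k .
\]

For the lower bound, take the digits given by Proposition~\ref{prop:tangent}. For a large $k'$, choose a tile of $\A_{k'}$ whose word consists of the first of these digits. Its successive images under the maps $\sigma_j$ fill a square of side $\ell=L_{k'}$, which we view as the torus $\Lambda$. For $j\le k$, let $x_j$ be the $j$-state made of the tiles of level $j$ of this square, except for the two outermost layers. It has a single hole $X_j$, which winds around the torus.

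We claim that $K_j(X_j)\ge e^{-c_j\ell}$, where $c_j$ may depend on $j$, $J_0$ and $\lambda$, but not on $\ell$. For $j=0$, keep only the term in which the removed tiles are put back. For the inductive step, note that $x_j$ is reduced, and that with $\U=\emptyset$ its clean macro-tiles form exactly $x_{j+1}$. All terms of~\eqref{eq:Knew} are non-negative, so we may keep only this one. It has $c=0$ and $\Xi=\exp\sum\omega(Y)$. The area of $X_{j+1}$ is linear in $\ell$. So, by~\eqref{eq:kp}, this term is at least $K_j(X_j)$ times a factor whose logarithm is linear in $\ell$. This proves the claim.

Now keep only the state $x_k$ in~\eqref{eq:rep}. Its tiles have $I_k\ge e^{-O(1)/T}$, by Proposition~\ref{prop:tangent}. Letting $k'\to\infty$, we obtain
\[
\psi\ge F_k-O(1)/V_k .
\]
As $k\to\infty$, both bounds tend to $F$, by~\eqref{eq:params}.
\end{proof}

By Proposition~\ref{prop:necessary}, the model is non-degenerate. This completes the proof of the main theorem.

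\subsection{Singularities and Chaos at Positive Temperature}\label{sec:applications}

Let $G$ be efficiently computable on $D$, and either $C^2$, or convex and Lipschitz. For a large integer $C$, the function $G+C(|\lambda|^2+T)$ is admissible. So $G$ is realised up to a quadratic polynomial.

\begin{corollary}
Each of the following behaviours occurs on $D$ for some nearest-neighbour model on $\Z^2$. We write $u=T-\frac12$, and $n=0$ except in the last item.
\begin{enumerate}
\item $\psi(T)=T^4$, so that the specific heat $T\psi''$ follows Debye's law exactly.
\item $\psi$ is $C^1$, and the specific heat diverges like $|u|^{-\alpha_\pm}$ as $u\to0^\pm$, for any given rationals $\alpha_+,\alpha_-\in(0,1)$.
\item $\psi$ is $C^1$ and is analytic for $u\ne0$, but the critical exponent $-\lim\log\psi''/\log|u|$ exists on neither side of $u=0$.
\item $\psi$ is $C^\infty$ and nowhere analytic.
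\item There is a first-order transition at every dyadic temperature in $(0,1)$.
\item Up to a quadratic polynomial, $\psi(T,h)$ is Landau's mean-field expression $\max_{|x|\le1}(hx-ux^2-x^4)$.
\end{enumerate}
\end{corollary}

\begin{proof}
All functions involved are computable in polynomial time. Items~1 and~6 are immediate. For item~2, take $G=\max(u,0)^{2-\alpha_+}+\max(-u,0)^{2-\alpha_-}$.

For item~3, take $G=\sum_jb_j^{1/2}(u^2+b_j^2)^{1/2}$ with $b_j=2^{-j!}$. Then $G''=\sum_jb_j^{5/2}(u^2+b_j^2)^{-3/2}$. This is at least $|u|^{-1/2}/3$ at $|u|=b_j$, and at most $|u|^{-o(1)}$ at $|u|=b_j^{5/6}$.

For item~4, take $G=\sum_j2^{-j^2}\cos(2^jT)$. For each $j$, it has period $2^{1-j}\pi$ up to an entire function. If it were analytic on an interval, it would therefore be analytic on $\R$, and its Fourier coefficients would decay exponentially. They do not.

For item~5, take $G=\sum_j4^{-j}\sum_{0<i<2^j}|T-i2^{-j}|$. The inner sums have a closed form.
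\end{proof}

Finally, we return to chaotic temperature dependence. Gayral, Sablik and Taati~\cite[Section~3.2]{GST} show that the non-empty connected $\Pi_2$-computable compact subsets of a cube are the accumulation sets of computable rational sequences $(x_j)$ in that cube with $|x_{j+1}-x_j|\to0$. For finitely many observables, their realisation theorem has the following counterpart, which holds at positive temperature as well as at zero temperature.

\begin{corollary}
Let $T_c\in[0,1)$ be rational, and let $K\subseteq[-1,1]^n$ be non-empty, compact, connected and $\Pi_2$-computable. There is a nearest-neighbour model on $\Z^2$ with the following property. For every choice of equilibrium states $\mu_T$ at zero field, the accumulation set of $(\mu_T(\varphi_i))_{1\le i\le n}$ as $T\searrow T_c$ is $K$. In particular, if $K$ is not a singleton, no such choice converges.
\end{corollary}

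\begin{proof}
Take a sequence $(x_j)$ as above. By repeating its terms, as in~\cite{GST}, we may assume that $x_j$ is computable in time $j^{O(1)}$. With $u=T-T_c$, let
\[
G(T,h)=\max\Big\{\sum_i|h_i|,\ \sup_j\big(2^{1-j}u-4^{-j}+h\cdot x_j\big)\Big\}.
\]
Dropping the terms with $j>p$ changes $G$ by at most $2^{-p}$. So $F=G+|\lambda|^2$ is efficiently computable, and it is admissible.

For $u>0$ and $h=0$, the $j$-th term equals $u^2-(u-2^{-j})^2$. Hence, near such a point, $G$ is the maximum of at most two consecutive terms, whose indices tend to infinity as $u\to0$. An equilibrium state defines an affine function supporting $\psi=F$. Therefore $(\mu_T(\varphi_i))_i$ lies on the corresponding segment $[x_j,x_{j+1}]$, and equals $x_j$ when $u=2^{-j}$. The accumulation set is thus $K$.
\end{proof}

\appendix
\section{Notations}

\begin{tabular}{ll}
$\psi$, $F$, $F_k$ & minus the free energy, its target, smooth approximations of the target\\
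$\A_k$, $\sigma_k$ & tileset of level $k$, map from $\A_{k+1}$ to macro-tiles\\
$N_k$, $L_k$, $V_k$ & zoom factor, side and area of a tile of level $k$\\
$J_k$, $M_k$ & cost of an error at level $k$, largest side of a patched hole\\
$\eps$, $m$, $\M_k$ & flavour, word, set of accepted words\\
$g_k$, $I_k$, $K_k$ & minus the free energy of a tile, weight of a tile, weight of a hole\\
$G_k$, $R_k$ & sum of $g_k$ over a macro-tile, thermal correction at level $k$
\end{tabular}

\begin{thebibliography}{99}
\bibitem{AI} D.~Aharonov and S.~Irani, \emph{Hamiltonian complexity in the thermodynamic limit}, arXiv:2107.06201.
\bibitem{AL} M.~Aizenman and J.~L.~Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A 21 (1988).
\bibitem{BDLT} S.~Balasubramanian, M.~Davydova, T.-C.~Lin and R.~Thorngren, \emph{A thermally and perturbatively stable classical spin model in two dimensions}, arXiv:2610.22548.
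\bibitem{BK} C.~Borgs and R.~Koteck\'y, \emph{A rigorous theory of finite-size scaling at first-order phase transitions}, J. Stat. Phys. 61 (1990).
\bibitem{CH} J.-R.~Chazottes and M.~Hochman, \emph{On the zero-temperature limit of Gibbs states}, Comm. Math. Phys. 297 (2010).
\bibitem{DN} R.~L.~Dobrushin and B.~S.~Nakhapetyan, \emph{Strong convexity of the pressure for lattice systems of classical statistical physics}, Theoret. Math. Phys. 20 (1974).
\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012); arXiv:0910.2415.
\bibitem{Gacs} P.~G\'acs, \emph{Reliable cellular automata with self-organization}, J. Stat. Phys. 103 (2001).
\bibitem{GKK} K.~Gaw\k{e}dzki, R.~Koteck\'y and A.~Kupiainen, \emph{Coarse-graining approach to first-order phase transitions}, J. Stat. Phys. 47 (1987).
\bibitem{GST} L.~Gayral, M.~Sablik and S.~Taati, \emph{Characterisation of the set of ground states of uniformly chaotic finite-range lattice models}, arXiv:2302.07326.
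\bibitem{GMW} O.~Goldreich, S.~Micali and A.~Wigderson, \emph{Proofs that yield nothing but their validity or all languages in NP have zero-knowledge proof systems}, J. ACM 38 (1991).
\bibitem{GR} R.~B.~Griffiths and D.~Ruelle, \emph{Strict convexity (``continuity'') of the pressure in lattice systems}, Comm. Math. Phys. 23 (1971).
\bibitem{HM} M.~Hochman and T.~Meyerovitch, \emph{A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. 171 (2010).
\bibitem{HLT} X.~Hou, W.~Lin and X.~Tian, \emph{Complete realization of multifractal entropy spectra and pressure functions}, arXiv:2605.20617.
\bibitem{KP} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986).
\bibitem{KQ} T.~Kucherenko and A.~Quas, \emph{Flexibility of the pressure function}, Comm. Math. Phys. 395 (2022).
\bibitem{KQW} T.~Kucherenko, A.~Quas and C.~Wolf, \emph{Multiple phase transitions on compact symbolic systems}, Adv. Math. 385 (2021).
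\bibitem{Mie} J.~Mi\k{e}kisz, \emph{Stable quasicrystalline ground states}, J. Stat. Phys. 88 (1997).
\bibitem{MT} J.~Mi\k{e}kisz and S.~Taati, \emph{Quasicrystalline Gibbs states in 4-dimensional lattice-gas models with finite-range interactions}, arXiv:2512.24436.
\bibitem{Ruelle} D.~Ruelle, \emph{Thermodynamic formalism}, 2nd ed., Cambridge University Press, 2004.
\bibitem{Uel} D.~Ueltschi, \emph{Cluster expansions and correlation functions}, Mosc. Math. J. 4 (2004).
\bibitem{WC} J.~D.~Watson and T.~S.~Cubitt, \emph{Computational complexity of the ground state energy density problem}, arXiv:2107.05060.
\bibitem{Zah} M.~Zahradn\'ik, \emph{An alternate version of Pirogov--Sinai theory}, Comm. Math. Phys. 93 (1984).
\end{thebibliography}

\end{document}
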